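\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\zd}{z^\dagger}
\newcommand{\zpd}{z^{\prime\dagger}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\begin{center}
{\LARGE\sffamily Local quantum field theories\\[2mm] for the RSOS kink $S$-matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
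\end{center}

\begin{abstract}
We solve the inverse scattering problem for the RSOS $S$-matrices of all ADE Dynkin diagrams, which include those proposed for the massive $\phi_{1,3}$ perturbations of the unitary minimal models. Each of them is the $S$-matrix of an asymptotically complete Haag--Kastler net, with one vacuum for each vertex of the diagram and soliton sectors between the vacua.
\\
The main step is a proof of modular nuclearity at every distance. It implies that each vacuum is cyclic for the observables of arbitrarily small regions.
\\
Finally, we construct a non-invertible symmetry of the net with $SU(2)$ fusion rules at finite level, and show that it is spontaneously broken.
\end{abstract}

\centerline{PACS numbers: 11.10.Cd, 11.55.Ds, 02.30.Ik}

\section{Introduction}

For many integrable quantum field theories in two dimensions, the $S$-matrix is known exactly, but it has not been proved that a local theory with this $S$-matrix exists. The problem takes a particular form when there are several vacua. The particles are then kinks, a multi-particle state is labelled by a path on the graph of vacua, and the vacua need not be related by any symmetry group. Two lines of work bear on this problem, and we recall them in turn.

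\bigskip

The first is the bootstrap of factorized scattering \cite{ZZ}. Around 1990 it was applied to the massive $\phi_{1,3}$ perturbations of the unitary minimal models, starting with the tricritical Ising model \cite{RSOS}. The resulting kink $S$-matrices are built from the weights of the restricted solid-on-solid (RSOS) lattice models, which exist for every ADE diagram \cite{ABF}. They were tested by the thermodynamic Bethe ansatz \cite{TBA}. More recently, Copetti, C\'ordova and Komatsu \cite{CCK} argued that compatibility with the non-invertible symmetry of these flows selects a form of the $S$-matrix whose crossing relation contains quantum dimensions. In these works the existence of the field theory is assumed.

\bigskip

The second line is operator-algebraic. Schroer observed that the Zamolodchikov--Faddeev (ZF) algebra provides fields localized in wedges \cite{Schroer}. Buchholz and Lechner \cite{BL} showed that the modular nuclearity condition of \cite{BDL} then yields observables in bounded regions, and Lechner applied this to scalar $S$-matrices \cite{L08}. Wedge-local fields for matrix-valued $S$ were constructed in \cite{LS}.

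Alazzawi and Lechner \cite{AL}, whose work is the closest to ours, reduced nuclearity in the matrix case to the existence of certain analytic intertwiners. They found these for a class of diagonal $S$-matrices and left the non-diagonal case open. Their estimates also require the regions to exceed a minimal size, even for scalar $S$. All these constructions have a single vacuum and ordinary crossing symmetry.

\bigskip

The question is thus whether the RSOS $S$-matrices, which are non-diagonal and have several vacua, come from local quantum field theories. We prove that they do, with no minimal size. The proof uses no intertwiner. Instead we compare the norm of $S$ with one scalar rational function. A potential-theoretic argument then shows that the $n$-kink part of the nuclear norm decays like $e^{-cn^{3/2}}$, which dominates all combinatorial factors. We do not study the short-distance limit: the identification of these theories with perturbed minimal models remains that of \cite{RSOS,TBA}.

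The plan is the following. In section \ref{sZF} we introduce ZF algebras for kinks and their wedge algebras. Section \ref{sNuc} proves modular nuclearity. In section \ref{sLoc} we obtain the local algebras, the vacuum and soliton sectors, and the $S$-matrix (theorems \ref{tNet} and \ref{tScat}). In section \ref{sSym} we construct the non-invertible symmetry from the generators of a transmitting defect and compute its action on the vacua. Standard modular theory is used as in \cite{Tak}.

\section{ZF algebras for kinks}\label{sZF}

\subsection{Basic structures}

Let $\Gamma$ be a finite connected graph with at least one edge. Its vertices $a,b,\dots$ label the vacua. Its oriented edges $e,f,\dots$ label the kinks, all of mass $m>0$. The edge $e$ runs from $e_-$ to $e_+$, and $\bar e$ is the reversed edge. We fix weights $\mu_a>0$ and set
\[
w_e=(\mu_{e_+}/\mu_{e_-})^{1/2}=w_{\bar e}^{-1}.
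\]
Let $K_n$ be the Hilbert space with the paths of length $n$ as orthonormal basis. The symbol $\otimes$ between paths denotes concatenation, and gives zero if the ends do not match. If an operator $X$ on $K_2$ preserves both ends of a path, $X_k$ denotes its action on the edges $k,k+1$ in $K_n$. We write $X^{ef}_{gh}=\langle ef,X\,gh\rangle$, which is zero unless $ef$ and $gh$ are paths with the same ends. In that case $w_ew_f=w_gw_h$.

We call a function $S(\zeta)$ with values in such operators \emph{admissible} if, for some $\alpha>0$ and $0<\kappa\le\min(1,\alpha/2)$, it is analytic and bounded on $-\kappa\le\im\zeta\le\pi+\kappa$ and satisfies, for real $\theta,\eta$,
\begin{gather}
S(\theta)^*=S(\theta)^{-1}=S(-\theta),\quad
S_1(\theta)S_2(\theta+\eta)S_1(\eta)=S_2(\eta)S_1(\theta+\eta)S_2(\theta),\label{S1}\\
S^{ef}_{gh}(i\pi-\theta)=\frac{w_e}{w_h}\,S^{f\bar h}_{\bar eg}(\theta),\label{S2}\\
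S(0)=-1,\qquad \|S(-\zeta)\|\le\Big|\frac{\zeta+i\alpha}{\zeta-i\alpha}\Big|\quad\text{for }0\le\im\zeta\le\kappa .\label{S3}
\end{gather}
Equation (\ref{S2}) is the modified crossing relation of \cite{CCK}. Conjugating it and using $S(\zeta)^*=S(-\bar\zeta)$, one gets
\begin{equation}\label{PCT}
S^{ef}_{gh}(i\pi-\theta)=\frac{w_g}{w_f}\,S^{\bar ge}_{h\bar f}(\theta),
\qquad\text{hence}\qquad S^{ef}_{gh}=S^{\bar h\bar g}_{\bar f\bar e}.
\end{equation}
Sections \ref{sWedge} to \ref{sLoc} apply to any admissible $S$.

The Fock space is the path version of that of \cite{LM,LS}; see \cite{KW} for twisted Fock bimodules in general. By (\ref{S1}), the operators
\begin{equation}\label{exch}
(D_k\Psi)(\theta)=S_k(\theta_{k+1}-\theta_k)\,\Psi(\theta_1,\dots,\theta_{k+1},\theta_k,\dots,\theta_n)
\end{equation}
generate a unitary representation of the permutation group on $L^2(\RR^n;K_n)$. Let $\Pi_n$ be the projection onto its invariant subspace $\ch_n$. Let $\ch_0=K_0$, with basis $\Omega_a$, and set
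\[
\ch=\bigoplus_{n\ge0}\ch_n,\qquad \Omega=\sum_a\mu_a^{1/2}\,\Omega_a .
\]
We denote by $\cd$ the subspace of finite particle number. The projections onto paths starting at $a$ and ending at $b$ are $P_a$ and $Q_b$, and $\ch^{ab}=P_aQ_b\ch$.

The translation $U(x)$ multiplies by $\prod_je^{ip(\theta_j)\cdot x}$, where $p(\theta)=m(\cosh\theta,\sinh\theta)$. Writing $\Psi(\theta)=\int\widehat\Psi(\nu)e^{i\nu\cdot\theta}d^n\nu$, let $\Delta$ be multiplication by $e^{2\pi\sum\nu_j}$. The $\Delta^{it}$ shift all rapidities and are the boosts. By (\ref{PCT}),
\[
(J\Psi)^{e_1\dots e_n}(\theta_1,\dots,\theta_n)=\overline{\Psi^{\bar e_n\dots\bar e_1}(\theta_n,\dots,\theta_1)},\qquad J\Omega_a=\Omega_a,
\]
is an antiunitary involution of $\ch$. It implements $x\mapsto-x$, and $JP_aJ=Q_a$.

For $\psi\in L^2(\RR)$ and $\Psi\in\ch_n$, the ZF operators are
\[
\zd_e(\psi)\Psi=\sqrt{n+1}\;\Pi_{n+1}(\psi e\otimes\Psi),\qquad
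(z_e(\theta)\Psi)^{e_2\dots e_n}=\sqrt n\;\Psi^{ee_2\dots e_n}(\theta,\cdot).
\]
For $n=1$ the last vector is $\Psi^e(\theta)\Omega_{e_+}$. We put $z_e(\psi)=\int\psi(\theta)z_e(\theta)d\theta$, the adjoint of $\zd_e(\bar\psi)$ on $\cd$. One has $\sum_e\int\|z_e(\theta)\Psi\|^2d\theta=n\|\Psi\|^2$. From (\ref{exch}) and
\[
(n+1)\,\Pi_{n+1}(\psi e\otimes\Psi)=\sum_{k=0}^nD_k\cdots D_1(\psi e\otimes\Psi)
\]
one reads off the exchange relations
\begin{align}
z_f(\eta)z_e(\theta)&=\sum_{g,h}S^{ef}_{gh}(\eta-\theta)\,z_h(\theta)z_g(\eta),\label{ZF1}\\
z_e(\theta)\zd_g(\eta)&=\delta_{eg}\,\delta(\theta-\eta)P_{e_+}+\sum_{f,h}S^{ef}_{gh}(\eta-\theta)\,\zd_f(\eta)z_h(\theta).\label{ZF2}
\end{align}
The operators $\zpd_e(\psi)=J\zd_{\bar e}(\bar\psi)J$ and $z'_e(\psi)=Jz_{\bar e}(\bar\psi)J$ act in the same way at the right end of a path.

\subsection{The RSOS matrices}

Let $\Gamma$ be an ADE Dynkin diagram with Coxeter number $\ell\ge3$. Let $\mu$ be the Perron--Frobenius vector of its adjacency matrix, with eigenvalue $\delta=2\cos(\pi/\ell)$. The operator defined on paths with the same ends by
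\[
E^{ef}_{gh}=\delta_{f\bar e}\,\delta_{h\bar g}\,w_ew_g
\]
is self-adjoint and obeys the Temperley--Lieb relations $E^2=\delta E$ and $E_kE_{k\pm1}E_k=E_k$. The RSOS matrix is
\begin{gather}
S(\zeta)=S_0(\zeta)\Big(1+\frac{\sinh(\zeta/\ell)}{\sinh((i\pi-\zeta)/\ell)}\,E\Big),\label{rsos}\\
S_0(\zeta)=-\exp\Big(i\int_0^\infty\frac{dk}k\,\frac{\sin(k\zeta)\,\sinh\frac{(\ell-1)\pi k}2}{\sinh\frac{\ell\pi k}2\,\cosh\frac{\pi k}2}\Big),\qquad|\im\zeta|<\pi .\nonumber
\end{gather}
The diagram $A_{\ell-1}$ corresponds to the diagonal minimal model of central charge $1-6/\ell(\ell+1)$.

\begin{lem}\label{lRSOS}
The matrix (\ref{rsos}) is admissible, with $\alpha=\pi$ and $\kappa=1$.
\end{lem}
\prf
The eigenvalue of $S$ is $S_0$ on the kernel of $E$, and
\[
S_0(\zeta)\,b(\zeta),\qquad b(\zeta)=\frac{\sinh((i\pi+\zeta)/\ell)}{\sinh((i\pi-\zeta)/\ell)},
\]
on its range. This gives unitarity and $S(0)=-1$. The Yang--Baxter equation is the standard consequence of the Temperley--Lieb relations \cite{ABF}.

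The integral shows that $S_0^{\pm1}$ are bounded for $|\im\zeta|\le\pi/2$. For $\zeta=i\pi/2+\theta$ it gives
\begin{equation}\label{S0cr}
\frac{S_0(\zeta)}{S_0(i\pi-\zeta)}
=\exp\Big(2i\int_0^\infty\frac{dk}k\sin(k\theta)\frac{\sinh\frac{(\ell-1)\pi k}2}{\sinh\frac{\ell\pi k}2}\Big)
=\frac{\sinh((i\pi-\zeta)/\ell)}{\sinh(\zeta/\ell)}.
\end{equation}
The map $X^{ef}_{gh}\mapsto(w_e/w_h)X^{f\bar h}_{\bar eg}$ exchanges $1$ and $E$. With (\ref{S0cr}), this proves (\ref{S2}) and continues $S$ boundedly to $-\pi/2\le\im\zeta\le3\pi/2$.

By (\ref{S0cr}), the function $q(\zeta)=(\zeta-i\pi)/((\zeta+i\pi)S_0(\zeta))$ is analytic and bounded on $0\le\im\zeta\le\pi$. It has modulus one on $\RR$, and
\[
|q(\theta+i\pi)|^2=\frac{\theta^2}{\theta^2+4\pi^2}\Big(1+\frac{\sin^2(\pi/\ell)}{\sinh^2(\theta/\ell)}\Big)
\le\frac{\theta^2+\pi^2}{\theta^2+4\pi^2}\le1 .
\]
Hence $|q|\le1$ on the strip. Moreover $|b|\ge1$ there, because
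$\sin^2\frac{\pi+y}\ell-\sin^2\frac{\pi-y}\ell=\sin\frac{2\pi}\ell\sin\frac{2y}\ell\ge0$ for $0\le y\le\pi$. Thus $\|S(-\zeta)\|\le|S_0(\zeta)|^{-1}$, and (\ref{S3}) follows.
\finprf

Formula (\ref{rsos}) is the form advocated in \cite{CCK}. The older form has the additional factor $(w_e/w_h)^{i\zeta/\pi}$ in $S^{ef}_{gh}$. It results from multiplying the wave functions by the phases $\prod_jw_{e_j}^{-i\theta_j/\pi}$. The net constructed below therefore realizes it as well, in that phase convention for the kink states.

\subsection{Corresponding wedge algebras}\label{sWedge}

Let $W_R=\{x^1>|x^0|\}$ and $W_L=-W_R$. For a Schwartz function $u$, put $u^\pm(\theta)=\int u(x)e^{\pm ip(\theta)\cdot x}d^2x$, and define on $\cd$
\begin{equation}\label{fields}
\phi_e(u)=\zd_e(u^+)+w_e\,z_{\bar e}(u^-),\qquad
\phi'_e(u)=\zpd_e(u^+)+w_e^{-1}z'_{\bar e}(u^-).
\end{equation}
On $\cd$ one has $\phi_e(u)^*=w_e\phi_{\bar e}(\bar u)$ and $J\phi_e(u)J=\phi'_{\bar e}(\bar u(-\,\cdot))$. The vectors of $\cd$ are entire analytic for linear combinations of these fields. So Hermitian combinations are essentially self-adjoint, and if two of them commute on $\cd$, their exponentials commute.

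Let $\cl$ be the von Neumann algebra generated by the $P_a$ and the $e^{i(\phi_e(u)+\phi_e(u)^*)}$ with $u\in C_c^\infty(W_L)$. We set
\[
\cm=\cl',\qquad\cl(x)=U(x)\cl\,U(x)^*,\qquad\cm(x)=\cl(x)'.
\]
The algebras $\cl$ and $\cm$ are boost invariant, and $\cm(x)\subset\cm$ for $x\in\overline{W_R}$.

We use the following facts from the free field. If $u\in C_c^\infty(W_L)$, then $u^+$ is entire, decays exponentially in $|\operatorname{Re}\zeta|$ uniformly on $0\le\im\zeta\le\pi$, and satisfies $u^+(\theta+i\pi)=u^-(\theta)$. These $u^+$ are dense in $L^2(\RR)$. For $W_R$ the strip is $-\pi\le\im\zeta\le0$. The next lemma adapts the argument of \cite{LS}.

\begin{lem}\label{lWedge}
One has $J\cl J\subset\cm$, and $\Omega$ is cyclic and separating for $\cl$ and $\cm$.
\end{lem}
\prf
Left and right creators commute, and so do the annihilators. Expanding $\Pi_{n+1}(\Psi\otimes\chi h)$ as above, one finds
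\[
[z_e(\psi),\zpd_h(\chi)]=\int\psi(\theta)\chi(\theta)\,t_{eh}(\theta)\,d\theta ,
\]
where $t_{eh}(\theta)$ acts on $\ch_n$ as multiplication by the matrix
\begin{equation}\label{mono}
t_{eh}(\theta)^{f_1\dots f_n}_{g_1\dots g_n}=\sum_{y_0=e,\;y_n=h}\ \prod_{j=1}^nS^{y_{j-1}f_j}_{g_jy_j}(\theta_j-\theta).
\end{equation}
The sum runs over the edges $y_1,\dots,y_{n-1}$. On $\ch_0$ one has $t_{eh}\Omega_a=\delta_{eh}\delta_{ae_-}\Omega_{e_+}$. When (\ref{S2}) is applied to each factor, the weights telescope, so that
\begin{equation}\label{monocr}
t_{eh}(\theta-i\pi)=(w_e/w_h)\,t_{\bar e\bar h}(\theta)^* .
\end{equation}
For $u\in C_c^\infty(W_L)$ and $v\in C_c^\infty(W_R)$ we get
\[
[\phi_e(u),\phi'_h(v)]=w_e\int u^-v^+\,t_{\bar eh}(\theta)\,d\theta-w_h^{-1}\int u^+v^-\,t_{e\bar h}(\theta)^*\,d\theta=0,
\]
by moving the first contour to $\RR-i\pi$. Also $P_a$ commutes with $\phi'$, and $Q_a$ with $\phi$. Hence $J\cl J\subset\cm$.

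The closure of $\cl\Omega$ contains all field polynomials applied to the $\Omega_a$. By induction on $n$ and the density of the $u^+$, it contains every $\ch_n$. So $\Omega$ is cyclic for $\cl$, and therefore for $J\cl J$ and $\cm$.
\finprf

\section{Modular nuclearity}\label{sNuc}

In this section $A\in\cm$ and $\|A\|\le1$. The positive constants $C,c$ may change from line to line, but do not depend on $A$, on $n$, or on the rapidities.

\subsection{Analytic continuation}

For $F,G\in L^2(\RR)$, we write $F\leadsto G$ if $\widehat G(\nu)=e^{\pi\nu}\widehat F(\nu)$. Equivalently, $F$ belongs to the Hardy space of the strip $-\pi<\im\zeta<0$, with lower boundary value $G$. This relation is closed in $L^2\oplus L^2$. It is preserved under multiplication by the boundary values of a function which is analytic and bounded on the closed strip.

Let $X$ be a quadratic form on $\cd$ which commutes with the $P_a$ and has bounded blocks $X_{kl}:\ch_l\to\ch_k$. Define
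\[
\cc(X)=\sum_g\int d\eta\;\zd_g(\eta)\,X\,z_g(\eta),\qquad\quad
A^{\rm c}=\sum_{j\ge0}\frac{(-1)^j}{j!}\,\cc^j(A).
\]
The form $\cc(X)$ is of the same kind, and $\|\cc(X)_{kl}\|\le\sqrt{kl}\,\|X_{k-1,l-1}\|$ by the Cauchy--Schwarz inequality. The sum is finite in each block, and
\begin{equation}\label{Acon}
\|A^{\rm c}_{kl}\|\le\sum_j\binom kj^{1/2}\binom lj^{1/2}\le2^{(k+l)/2}.
\end{equation}
The blocks of $A^{\rm c}$ are the analogues of the contracted matrix elements of \cite{L08,AL}. The next lemma extends the crossing property proved there.

\begin{lem}\label{lCross}
For $\Psi,\Phi\in\cd$ one has, as functions of $\theta$,
\[
\langle\Psi,z_e(\theta)A^{\rm c}\,\Phi\rangle\ \leadsto\ w_e\,\langle\Psi,A^{\rm c}\zd_{\bar e}(\theta)\Phi\rangle .
\]
\end{lem}
\prf
Put $F=\langle\Psi,[z_e(\theta),A]\Phi\rangle$ and $G=w_e\langle\Psi,[A,\zd_{\bar e}(\theta)]\Phi\rangle$. For fixed particle numbers, their $L^2$ norms are bounded by a multiple of $\|\Psi\|\|\Phi\|$. As a form on $\cd$, $A$ commutes with $\phi_{\bar e}(\bar u)$ for $u\in C_c^\infty(W_L)$. This says $\langle u^+,F\rangle=\langle u^-,G\rangle$. The self-adjoint operator $e^{-\pi\nu}$ maps $u^+$ to $u^-$. The $u^+$ form a core for it, since they are dense and invariant under rapidity shifts. Therefore
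\begin{equation}\label{one}
\langle\Psi,[z_e(\theta),A]\Phi\rangle\leadsto w_e\langle\Psi,[A,\zd_{\bar e}(\theta)]\Phi\rangle .
\end{equation}

For a family of forms $Y=(Y_e)$, set
\begin{align*}
(\cc_\theta Y)_e&=\sum_{f,g,h}\int d\eta\;S^{ef}_{gh}(\eta-\theta)\,\zd_f(\eta)\,Y_h\,z_g(\eta),\\
(\cc'_\theta Y)_e&=\sum_{f,g,h}\int d\eta\;S^{fh}_{eg}(\theta-\eta)\,\zd_f(\eta)\,Y_h\,z_g(\eta).
\end{align*}
The relations (\ref{ZF2}) and (\ref{ZF1}) give respectively
\[
z(\theta)\,\cc(X)=Xz(\theta)+\cc_\theta\big(z(\theta)X\big),\qquad
\cc(X)\,z(\theta)=\cc_\theta\big(Xz(\theta)\big).
\]
By induction, $z(\theta)\,\cc^j(A)=j\,\cc_\theta^{j-1}(Az(\theta))+\cc_\theta^j(z(\theta)A)$. Summing over $j$ gives the first of the identities
\begin{equation}\label{two}
z(\theta)A^{\rm c}=e^{-\cc_\theta}[z(\theta),A],\qquad
A^{\rm c}\zd(\theta)=e^{-\cc'_\theta}[A,\zd(\theta)] .
\end{equation}
The second is the adjoint of the first for $A^*$.

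A matrix element of $\cc_\theta^j[z(\theta),A]$ is a finite sum of integrals over $\eta_1,\dots,\eta_j$. Each integrand is a product of $j$ entries of $S(\eta_i-\theta)$ and of a matrix element of $[z_h(\theta),A]$ between vectors $z(\eta_j)\cdots z(\eta_1)\Psi$ and $z(\eta_j)\cdots z(\eta_1)\Phi$. The product of the norms of these vectors is integrable. Since $\leadsto$ is closed, we may continue in $\theta$ under the integral, using (\ref{one}). By (\ref{S2}),
\[
S^{ef}_{gh}(\eta-\theta+i\pi)\,w_h=w_e\,S^{f\bar h}_{\bar eg}(\theta-\eta).
\]
Applying this to each factor gives $(\cc_\theta^j[z(\theta),A])_e\leadsto w_e(\cc_\theta^{\prime j}[A,\zd(\theta)])_{\bar e}$ in matrix elements. The lemma follows from (\ref{two}).
\finprf

Let $e_1\dots e_n$ be a path from $a$ to $b$. Let $\psi_1,\dots,\psi_n\in L^2(\RR)$ have compactly supported Fourier transforms, and put $\psi_j^\pi=\psi_j(\cdot-i\pi)$. Note that $A$ commutes with $P_a$, and that $A^{\rm c}_{kl}=A_{kl}$ if $kl=0$. Applying the lemma $k$ times, with $0\le k\le n$, we obtain
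\begin{multline}\label{kcross}
\int(A\Omega)^{e_1\dots e_n}\prod_j\psi_j(\theta_j)\,d^n\theta
=\sqrt{\frac{\mu_a}{n!}}\;w_{e_1}\cdots w_{e_k}\\
\times\big\langle\Omega_b,\;z_{e_n}(\psi_n)\cdots z_{e_{k+1}}(\psi_{k+1})\,A^{\rm c}\,
\zd_{\bar e_k}(\psi^\pi_k)\cdots\zd_{\bar e_1}(\psi^\pi_1)\,\Omega_a\big\rangle .
\end{multline}
By (\ref{Acon}) and $\dim K_n\le C^n$, it follows that
\begin{equation}\label{kbound}
\Big\|\int(A\Omega)_n\prod_j\psi_j(\theta_j)\,d^n\theta\Big\|\le C^n\prod_{j\le k}\|\psi_j^\pi\|\prod_{j>k}\|\psi_j\| .
\end{equation}

\begin{lem}\label{lBW}
The modular operator and conjugation of $(\cm,\Omega)$ are $\Delta$ and $J$. In particular $\cm=J\cl J$ and $\|\Delta^{1/4}A\Omega\|\le\|\Omega\|$. The algebras $\cm$ and $\cl$ are factors of type III.
\end{lem}
\prf
Since $\mu_a^{1/2}w_{e_1}\cdots w_{e_n}=\mu_b^{1/2}$, the case $k=n$ of (\ref{kcross}) says $\Delta^{1/2}A\Omega=JA^*\Omega$. The space $\cm\Omega$ is dense and boost invariant, so it is a core for $\Delta^{1/2}$. This identifies the modular objects.

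A boost invariant $X\in\cm$ has $X\Omega\in\ch_0$. As $\Omega$ is separating, $X$ is a linear combination of the $Q_a$. This applies to the centre of $\cm$. Such a combination commutes with all the $\phi'_e$ only if it is a scalar, because $\Gamma$ is connected. So $\cm$ is a factor. If it were semifinite, we would have $\Delta^{it}=h^{it}Jh^{it}J$ with $h$ affiliated with the finite-dimensional algebra of boost invariant elements. Then $\Delta$ would have finite spectrum, which is false.
\finprf

From now on we fix $n\ge1$ and write $\Psi=(\Delta^{1/4}A\Omega)_n$.

\begin{lem}\label{lTube}
The function $\Psi$ extends analytically to the tube $\mathcal T=\{|\im\zeta_j|<\kappa/2\}$, and $e^{-\sum\zeta_j^2}\Psi(\zeta)$ is bounded on each closed subtube. If $\zeta\in\mathcal T$ and $\im\zeta_{j+1}-\im\zeta_j\ge d$ for all $j$, where $0<d\le1$, then
\begin{equation}\label{ordered}
\|\Psi(\zeta)\|\le(Cn/d)^n .
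\end{equation}
Moreover,
\begin{equation}\label{thin}
\|\Psi(\zeta)\|\le(Cn^3)^n\qquad\text{if all }\ |\im\zeta_j|\le\kappa/(10n^2).
\end{equation}
\end{lem}
\prf
First, let $\zeta$ be ordered as in (\ref{ordered}). Put $y_j=\im\zeta_j$, $y_0=-\pi/2$ and $y_{n+1}=\pi/2$. The gaps $d_k=y_{k+1}-y_k$, $0\le k\le n$, are at least $d$ and add up to $\pi$. For $r\in\ZZ^n$ let
\[
\Psi_r(\zeta)=\int_{r+[0,1)^n}\widehat\Psi(\nu)\,e^{i\nu\cdot\zeta}\,d^n\nu,\qquad R_k=r_1+\dots+r_k,\quad R_0=0 .
\]
This is the integral in (\ref{kbound}) for $\psi_j(\theta)=\frac1{2\pi}\int_{r_j}^{r_j+1}e^{i\nu(\zeta_j-i\pi/2-\theta)}d\nu$. We have
\[
\|\psi_j\|\le Ce^{r_j(\pi/2-y_j)},\qquad\|\psi_j^\pi\|\le Ce^{r_j(\pi/2-y_j)-\pi r_j},\qquad
\sum_jr_j\Big(\frac\pi2-y_j\Big)=\sum_{i=0}^nd_iR_i .
\]
Choose $k$ so that $R_k$ is maximal. Then
\[
\|\Psi_r(\zeta)\|\le C^ne^{-\sum_id_i(R_k-R_i)}\le C^ne^{-d\max_j|r_j|}\le C^ne^{-(d/n)\sum_j|r_j|}.
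\]
So $G(\zeta)=\sum_r\Psi_r(\zeta)$ converges uniformly in $\operatorname{Re}\zeta$ and obeys (\ref{ordered}).

Second, let $\gamma(\zeta)=e^{-\sum\zeta_j^2}$, and let $T_y$ be the closed operator $e^{-y\cdot\nu}$, which shifts the argument by $iy$. The partial sums of $\sum\gamma\Psi_r$ converge in $L^2$ to $\gamma\Psi$, and their shifts converge to $(\gamma G)(\cdot+iy)$. Hence $\gamma\Psi\in\dom T_y$ for every strictly increasing $y$ in the cube $(-\kappa/2,\kappa/2)^n$.

A vector $\Phi$ lies in $\dom T_y$ exactly when $\tau\mapsto\Phi(\cdot+\tau y)$ has a bounded continuous $L^2$-valued extension to $0\le\im\tau\le1$ which is analytic inside. So this domain is preserved under multiplication by bounded analytic functions on $\mathcal T$. By (\ref{exch}), permuting the variables of $\gamma\Psi$ multiplies it by such a function. Thus $\gamma\Psi\in\dom T_y$ for all $y$ in the cube with distinct entries, and by convexity for all $y$ in the cube. The Fourier--Laplace integral of $\gamma\Psi$ now gives the extension and its boundedness on closed subtubes. The extension equals $G$ at ordered points and still obeys the exchange relations.

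Third, let $d=\kappa/(10n^2)$, $|\im\zeta_j|\le d$ and $\lambda_j=3dj$. Consider $\Psi(\zeta+\tau\lambda)$ on $|\im\tau|\le1$. For $\im\tau=1$, (\ref{ordered}) applies. For $\im\tau=-1$, it applies after reversing the order of the variables. All differences of imaginary parts are at most $\kappa/n$, so by (\ref{S3}) each of the $n(n-1)/2$ exchanges costs at most $e^{C/n}$. The growth in $\tau$ is at most Gaussian, and the Phragm\'en--Lindel\"of principle gives (\ref{thin}).
\finprf

\subsection{Decay in the number of kinks}

The bounds so far grow with $n$. The decay comes from the zeros of $\Psi$ at coinciding rapidities. Condition (\ref{S3}) allows us to divide out these zeros without any loss when the variables are exchanged.

\begin{lem}\label{lDecay}
For all $\theta\in\RR^n$,
\[
\|\Psi(\theta)\|\le(2n)^{Cn}\,e^{-c\,n^2/\Lambda^2},\qquad\text{where}\quad\Lambda^2=1+\frac1n\sum_j\theta_j^2 .
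\]
\end{lem}
\prf
By (\ref{thin}) and continuity, we may assume that $n\ge8$ and that the $\theta_j$ are distinct.

Since $S(0)=-1$, the function $\Psi$ vanishes for $\zeta_k=\zeta_{k+1}$. By the exchange relations it vanishes whenever $\zeta_i=\zeta_j$ with $i\ne j$. Hence
\[
H(\zeta)=\Psi(\zeta)\prod_{i<j}\frac{\zeta_j-\zeta_i+i\alpha}{\zeta_j-\zeta_i}
\]
is analytic on $\mathcal T$. Suppose that $\xi=\zeta_{k+1}-\zeta_k$ has $\im\xi\ge0$, and let $\zeta'$ be $\zeta$ with these two variables exchanged. Then
\[
H(\zeta')=\frac{\xi-i\alpha}{\xi+i\alpha}\,S_k(-\xi)\,H(\zeta),
\]
so $\|H(\zeta')\|\le\|H(\zeta)\|$ by (\ref{S3}). Sorting the variables by increasing imaginary part can thus only increase $\|H\|$. Put $\varepsilon=\kappa/n$. If the imaginary parts are $\varepsilon$-separated, in any order, (\ref{ordered}) gives
\begin{equation}\label{Hb}
2\log\|H(\zeta)\|\le Cn\log n+\sum_{i\ne j}V(\zeta_i-\zeta_j),
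\end{equation}
where
\begin{equation}\label{V}
V(x+iy)=\frac12\log\frac{x^2+(|y|+\alpha)^2}{x^2+y^2}
=\int_0^\infty\cos(\nu x)\,e^{-|y|\nu}\,\frac{1-e^{-\alpha\nu}}\nu\,d\nu .
\end{equation}
Note that $0\le V(x+iy)\le\log(1+\alpha/|y|)$. We introduce
\[
\varrho(\nu)=\sum_je^{i\nu\theta_j},\qquad
\ce(y)=\int_0^\infty|\varrho(\nu)|^2\,e^{-y\nu}\,\frac{1-e^{-\alpha\nu}}\nu\,d\nu\quad(y>0).
\]
The function $\ce$ is decreasing, and by (\ref{V})
\begin{equation}\label{Eb}
\sum_{i,j}V(\theta_i-\theta_j+x+iy)\le\ce(|y|),\qquad\text{with equality for }x=0 .
\end{equation}

For a permutation $\sigma$, put $\lambda_j=\varepsilon\big(\sigma(j)-\frac{n+1}2\big)$. The function $\tau\mapsto H(\theta+\tau\lambda)$ is analytic on $|\im\tau|\le1$ and has at most Gaussian growth. It is bounded on the boundary by (\ref{Hb}), hence bounded. The logarithm of its norm is subharmonic. If $d\varpi$ is the harmonic measure of the strip at $0$, we get
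\begin{equation}\label{Jensen}
2\log\|\Psi(\theta)\|+\sum_{i\ne j}V(\theta_i-\theta_j)
\le Cn\log n+\int\sum_{i\ne j}V\big(\theta_i-\theta_j+\tau(\lambda_i-\lambda_j)\big)\,d\varpi(\tau).
\end{equation}

We now average over a uniformly distributed $\sigma$. For all $i\ne j$, the difference $\lambda_i-\lambda_j$ has the law of $Y=\lambda_1-\lambda_2$. By (\ref{Eb}) and $V\ge0$, the mean of the integral in (\ref{Jensen}) is at most the mean of $\ce(|Y|)$. One always has $|Y|\ge\varepsilon$. The probability that $|Y|<\kappa/4$ is at most $(n/2)/(n-1)<2/3$. Hence this mean is at most
\[
\tfrac23\,\ce(\varepsilon)+\tfrac13\,\ce(\kappa/4).
\]
On the left of (\ref{Jensen}) we use $V(x)\ge V(x+i\varepsilon)-\varepsilon/\alpha$. With (\ref{Eb}), it gives
\[
\sum_{i\ne j}V(\theta_i-\theta_j)\ge\ce(\varepsilon)-n\log(1+\alpha/\varepsilon)-n\kappa/\alpha .
\]
Since $\varepsilon\le\kappa/8$, we conclude that
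\[
2\log\|\Psi(\theta)\|\le Cn\log n-\tfrac13\big(\ce(\kappa/8)-\ce(\kappa/4)\big).
\]
Finally, for $0\le\nu\le1/\Lambda$ one has $|\varrho(\nu)|\ge\sum_j\cos(\nu\theta_j)\ge n/2$. Therefore
\[
\ce(\kappa/8)-\ce(\kappa/4)\ge\frac{n^2}4\int_0^{1/\Lambda}\big(e^{-\kappa\nu/8}-e^{-\kappa\nu/4}\big)\frac{1-e^{-\alpha\nu}}\nu\,d\nu\ge\frac{c\,n^2}{\Lambda^2},
\]
because the integrand is at least a constant times $\nu$ on $[0,1]$.
\finprf

\subsection{Nuclearity at every distance}

\begin{theo}\label{tNuc}
For every $x\in W_R$, there are normal functionals $c_i$ on $\cm$ and vectors $\xi_i\in\ch$ such that
\[
\Delta^{1/4}U(x)X\Omega=\sum_ic_i(X)\,\xi_i\quad(X\in\cm),\qquad\sum_i\|c_i\|\,\|\xi_i\|<\infty .
\]
\end{theo}
\prf
After a boost, $x=(0,s)$ with $s>0$. Shifting all rapidities by $-i\pi/2$ gives
\begin{equation}\label{damp}
(\Delta^{1/4}U(x)A\Omega)_n=e^{-ms\sum_j\cosh\theta_j}\,\Psi(\theta)=:\Psi_s(\theta).
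\end{equation}
The constants may now depend on $s$. We have $\sum_j\cosh\theta_j\ge n\Lambda^2/2$ and
$cn^2/\Lambda^2+msn\Lambda^2/4\ge\sqrt{cms}\;n^{3/2}$. So lemma \ref{lDecay} gives
\begin{equation}\label{small}
\|\Psi_s(\theta)\|\le(2n)^{Cn}\,e^{-cn^{3/2}}\prod_je^{-\frac{ms}2\cosh\theta_j}.
\end{equation}
By (\ref{thin}) and Cauchy's estimate, the derivatives of $\Psi_s$ of order at most four in each variable are bounded by $(2n)^{Cn}$.

Take a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{q\in\ZZ}\chi(\theta-q)^2=1$. For $q,r\in\ZZ^n$ and a path $\mathbf e$ of length $n$, let $\xi_{q,r,\mathbf e}$ be the image under $\Pi_n$ of
\[
\mathbf e\,\prod_j(2\pi)^{-1/2}\chi(\theta_j-q_j)\,e^{ir_j\theta_j}.
\]
These vectors have norm at most one. Expanding in Fourier series, $\Psi_s=\sum c_{q,r,\mathbf e}(A)\,\xi_{q,r,\mathbf e}$ with $c_{q,r,\mathbf e}(A)=\langle\xi_{q,r,\mathbf e},\Psi_s\rangle$. These functionals are normal, as one sees by approximating $\xi_{q,r,\mathbf e}$ from $\dom\Delta^{1/4}$ and using the bound of lemma \ref{lBW}. From (\ref{small}) and from integration by parts we get, respectively,
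\[
\|c_{q,r,\mathbf e}\|\le(2n)^{Cn}e^{-cn^{3/2}}\prod_je^{-|q_j|},\qquad
\|c_{q,r,\mathbf e}\|\le(2n)^{Cn}\prod_j(1+r_j^2)^{-2}.
\]
Taking the geometric mean, $\sum_{q,r,\mathbf e}\|c_{q,r,\mathbf e}\|\le(2n)^{Cn}e^{-cn^{3/2}/2}$. This is summable over $n\ge1$, and $\ch_0$ is finite-dimensional.
\finprf

\section{Local field theory with kinks}\label{sLoc}

\subsection{Observables, vacua and solitons}

For $y-x\in W_R$, let $O_{x,y}=(W_R+x)\cap(W_L+y)$. We define the observables of this double cone by
\[
\ca(O_{x,y})=\cm(x)\cap\cl(y).
\]
By construction, this net is isotonous, local and covariant under the proper Poincar\'e group. The observables commute with $P_a$ and $Q_b$, so each $\ch^{ab}$ carries a representation $\pi_{ab}$ of the net. It has positive energy, and is covariant under translations and boosts. We put $\omega_a=\langle\Omega_a,\cdot\;\Omega_a\rangle$.

\begin{theo}\label{tNet}
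Let $S$ be admissible, for instance one of the RSOS matrices (\ref{rsos}).
\begin{enumerate}
\item Every $\ca(O)$ is a factor of type III.
\item The representations $\pi_{ab}$ are irreducible, pairwise inequivalent, and satisfy Haag duality for double cones.
\item In $\ch^{aa}$, the vector $\Omega_a$ is the only translation invariant vector up to a factor, and there is a mass gap. It is cyclic and separating for $\pi_{aa}(\ca(O))$, for every double cone $O$.
\item The representation $\pi_{ab}$ is unitarily equivalent to $\pi_{aa}$ on the observables of any left wedge, and to $\pi_{bb}$ on those of any right wedge.
\end{enumerate}
\end{theo}
\prf
We adapt the arguments of \cite{BDL,Mu,BL,L08} to several vacua.

For $X\in\cl$ and $X'\in\cm(y)$ with $y\in W_R$, one has $\langle\Omega,XX'\Omega\rangle=\langle\Delta^{-1/4}X^*\Omega,\Delta^{1/4}X'\Omega\rangle$. By theorem \ref{tNuc}, this is an absolutely convergent sum of products of normal functionals. It thus defines a normal positive functional on the factor $\cl\,\bar\otimes\,\cm(y)$. Since $\Omega$ is cyclic for $\cl$, its GNS representation is $X\otimes X'\mapsto XX'$. After a translation, we have an isomorphism
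\begin{equation}\label{split}
\cl(x)\,\bar\otimes\,\cm(y)\simeq\cl(x)\vee\cm(y),\qquad y-x\in W_R .
\end{equation}
It is implemented by a unitary, because both sides are type III factors on separable Hilbert spaces. Taking commutants gives $\ca(O_{x,y})\simeq\cm(x)\,\bar\otimes\,\cl(y)$, which proves 1. It also shows that there is a type I factor between $\cl(x)$ and $\cl(y)$.

Write $\underline s=(0,s)$. If $X\in\bigcap_s\cm(\underline s)$, then (\ref{damp}) and lemma \ref{lBW} give
$\|(\Delta^{1/4}X\Omega)_n\|\le e^{-mns}\|X\|\|\Omega\|$ for all $s>0$. So $X\Omega\in\ch_0$, and $\bigcap_s\cm(\underline s)$ is spanned by the $Q_b$. Likewise $\bigcap_s\cl(-\underline s)$ is spanned by the $P_a$. By (\ref{split}) and the commutation theorem for tensor products, the commutant of all observables is
\[
\bigcap_s\big(\cl(-\underline s)\vee\cm(\underline s)\big)=\operatorname{span}\{P_aQ_b\}.
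\]
This proves irreducibility and inequivalence.

In the same way, the observables in $W_L+x$ have commutant $\{P_a\}''\vee\cm(x)$. So the von Neumann algebra they generate contains $P_a\cl(x)P_a$. That of $W_R+y$ contains $Q_b\cm(y)Q_b$. On $\ch^{ab}$, these two algebras generate the compression of $\cl(x)\vee\cm(y)$, which is $\pi_{ab}(\ca(O_{x,y}))'$. This is Haag duality, and 2 is proved.

Let $y-x$ and $y'-y$ lie in $W_R$. Choose type I factors between $\cl(x)$ and $\cl(y)$, and between $\cl(y)$ and $\cl(y')$. They give a decomposition $\ch=\mathcal K_1\otimes\mathcal K_2\otimes\mathcal K_3$ in which
\[
\cl(x)=F_1\otimes1\otimes1,\quad\cl(y)=\mathcal B(\mathcal K_1)\otimes F_2\otimes1,\quad
\cl(y')=\mathcal B(\mathcal K_1\otimes\mathcal K_2)\otimes F_3,
\]
with factors $F_i$. Then $\ca(O_{x,y})=F_1'\otimes F_2\otimes1$ and $\ca(O_{y,y'})=1\otimes F_2'\otimes F_3$ together generate $\ca(O_{x,y'})$. Hence the translates of any one $\ca(O_0)$ generate all observables, and act irreducibly on $\ch^{aa}$. Take $\overline{O_0}\subset O$. By the spectrum condition and the Reeh--Schlieder argument, a vector of $\ch^{aa}$ orthogonal to $\ca(O)\Omega_a$ is orthogonal to all products of such translates applied to $\Omega_a$. It therefore vanishes. The separating property follows by locality, and the other claims in 3 are clear from the form of $U$.

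Finally, $Q_a$ and $Q_b$ are equivalent projections in the type III factor $\cm(x)$. A partial isometry between them maps $\ch^{aa}$ onto $\ch^{ab}$ and commutes with $\cl(x)$. This proves 4 for left wedges, and $J$ gives the other case.
\finprf

\subsection{Scattering of kinks}

Kinks are created by operators localized in wedges, and we use the form of Haag--Ruelle theory developed for such operators in \cite{BBS,Duell}.

Let $X\in P_a\cl P_b$ be smooth under boosts. Let $\tilde u(k)=\int u(x)e^{ik\cdot x}d^2x$ be smooth, with compact support in $k^0>0$ meeting the spectrum of $U$ only in the mass shell. With $\epsilon(k)=(m^2+(k^1)^2)^{1/2}$, put
\[
\tilde u_\tau(k)=e^{i\tau(k^0-\epsilon(k))}\,\tilde u(k),\qquad
X_\tau=\int u_\tau(x)\,U(x)XU(x)^*\,d^2x .
\]
Then $\psi=X_\tau\Omega_b$ is a smooth, compactly supported one-kink wave function, independent of $\tau$. The velocity support is $\mathcal V=\{k^1/\epsilon(k):k\in\operatorname{supp}\tilde u\}$.

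We use the usual non-stationary phase estimate. The norm $\|u_\tau\|_1$ grows at most polynomially. If $\chi\in C_c^\infty(\RR^2)$ equals one near $\{1\}\times\mathcal V$, then $(1-\chi(x/\tau))u_\tau(x)$ is $O(|\tau|^{-\infty})$ in every Schwartz seminorm.

\begin{theo}\label{tScat}
Let $X_j\in P_{a_{j-1}}\cl P_{a_j}$, $u_j$, $\psi_j$ and $\mathcal V_j$ be as above, for $j=1,\dots,n$. Then
\begin{equation}\label{HR}
X_{1,\tau}\cdots X_{n,\tau}\,\Omega_{a_n}=\sqrt{n!}\;\Pi_n(\psi_1\otimes\dots\otimes\psi_n)+O(|\tau|^{-\infty}).
\end{equation}
This holds as $\tau\to+\infty$ if $\mathcal V_1<\dots<\mathcal V_n$, and as $\tau\to-\infty$ if $\mathcal V_1>\dots>\mathcal V_n$. The theory is asymptotically complete in every sector $\ch^{ab}$. Its $S$-matrix is factorized, with two-kink matrix $S$.
\end{theo}
\prf
The vector on the right of (\ref{HR}) is $\zpd(\psi_n)\cdots\zpd(\psi_2)\psi_1$, where $\zpd(\psi)=\sum_e\zpd_e(\psi^e)$. By induction on $n$, the left side is
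\[
X_{1,\tau}\,\zpd(\psi_n)\cdots\zpd(\psi_2)\,\Omega_{a_1}+O(|\tau|^{-\infty}).
\]
It remains to commute $X_{1,\tau}$ to the right. All these operators have bounded energy transfer, uniformly in $\tau$. So all vectors that occur have at most $N$ particles, for a fixed $N$, and it suffices to estimate $[X_{1,\tau},\zpd(\psi_j)]$ as a form on such vectors.

For $j\ge2$ we can write $\zpd(\psi_j)=\sum_e\phi'_e(v^e_\tau)$, where $\tilde v^e$ is $\tilde u_j$ times a smooth function. Choose a velocity $v_0$ strictly between $\mathcal V_1$ and $\mathcal V_j$, and let $x_\tau=(\tau,v_0\tau)$. Up to errors $O(|\tau|^{-\infty})$, we may replace $X_{1,\tau}$ by an element of $\cl(x_\tau)$, and $v^e_\tau$ by an element of $C_c^\infty(W_R+x_\tau)$. After this replacement the commutator vanishes by lemma \ref{lWedge}. This proves (\ref{HR}).

Since $P_a\cl P_b\Omega_b$ is dense in $\ch^{ab}$, the products $\psi_1\otimes\dots\otimes\psi_n$ allowed for $\tau\to+\infty$ are total in $L^2(\{\theta_1<\dots<\theta_n\};K_n)$. The map $\sqrt{n!}\,\Pi_n$ is unitary from this space onto $\ch_n$, and its inverse is $\sqrt{n!}$ times the restriction. The same holds for $\tau\to-\infty$ with the opposite order. This is asymptotic completeness.

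The outgoing and incoming wave functions of a vector of $\ch_n$ are thus $\sqrt{n!}$ times its restrictions to the two ordered regions. By (\ref{exch}), they are related by the product of the $n(n-1)/2$ matrices $S(|\theta_i-\theta_j|)$ which reverses the order. For $n=2$ and $\theta_1<\theta_2$ this reads $\Psi^{\rm out}(\theta_1,\theta_2)=S(\theta_2-\theta_1)\Psi^{\rm in}(\theta_2,\theta_1)$.
\finprf

\section{Spontaneous symmetry breaking}\label{sSym}

\subsection{Defect generators}

We return to the RSOS matrices. Following the treatment of purely transmitting defects in \cite{KL}, we let an auxiliary edge pass through all the kinks. As in \cite{CR}, the defect generators commute with the dynamics, and symmetry breaking is read from their action on the vacuum. The lattice counterparts are the topological defects of \cite{AFM}.

Let $\beta^2=-e^{-i\pi/\ell}$ and
\[
B=\beta+\beta^{-1}E,\qquad B^*=B^{-1}=\beta^{-1}+\beta E .
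\]
This is the limit of $S(\theta)$ for $\theta\to+\infty$, up to a phase. It satisfies
\begin{equation}\label{Bcr}
B_1B_2E_1=E_2B_1B_2,\qquad
B^{ef}_{gh}=\frac{w_e}{w_h}(B^{-1})^{f\bar h}_{\bar eg}=\frac{w_g}{w_f}(B^{-1})^{\bar ge}_{h\bar f}.
\end{equation}
Define $t_{eh}$ by (\ref{mono}), with every $S$ replaced by $B$. By the first relation in (\ref{Bcr}), $t_{eh}$ commutes with the $D_k$, so it acts on $\ch$. It maps $\ch^{e_-h_-}$ to $\ch^{e_+h_+}$, vanishes on the other sectors, and commutes with translations and boosts. Unitarity of $B_1\cdots B_n$ gives
\begin{equation}\label{tu}
\sum_ht_{eh}t_{e'h}^*=\delta_{ee'}P_{e_+},\qquad\sum_et_{eh}^*t_{eh'}=\delta_{hh'}Q_{h_-}.
\end{equation}
Applying (\ref{Bcr}) to each factor, as for (\ref{monocr}), we obtain
\begin{equation}\label{tc}
t_{eh}=(w_e/w_h)\,t_{\bar e\bar h}^*,\qquad Jt_{eh}J=t_{\bar h\bar e}^*=(w_e/w_h)\,t_{he}.
\end{equation}
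Separating the first factor of the product gives the exchange relation
\begin{equation}\label{tz}
z_f(\theta)\,t_{eh}=\sum_{g,y}B^{ef}_{gy}\;t_{yh}\,z_g(\theta).
\end{equation}

\subsection{Symmetry breaking for the RSOS models}

Non-invertible symmetries act on local observables by completely positive maps \cite{OT}. In our case the basic map is
\[
\cn(X)=\sum_{e,h}w_e^{-2}\;t_{eh}\,X\,t_{eh}^* .
\]

\begin{theo}\label{tSym}
The map $\cn$ preserves every local algebra $\ca(O)$, commutes with the proper Poincar\'e group, and satisfies $\cn(1)=\delta$. There are completely positive maps $\cn_0=\mathrm{id}$, $\cn_1=\cn$, $\cn_2,\dots,\cn_{\ell-2}$ of the net which obey the fusion rules of $SU(2)$ at level $\ell-2$:
\begin{equation}\label{fusion}
\cn_1\cn_j=\cn_{j-1}+\cn_{j+1}\quad(1\le j\le\ell-2),\qquad\cn_{\ell-1}=0 .
\end{equation}
The action on the vacua is given by the adjacency matrix of $\Gamma$:
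\begin{equation}\label{vac}
\mu_a\,\omega_a\circ\cn=\sum_{b\sim a}\mu_b\,\omega_b .
\end{equation}
In particular, none of the $\omega_a$ is invariant under $\cn/\delta$.
\end{theo}
\prf
By (\ref{tu}), $\cn(1)=\sum_ew_e^{-2}P_{e_+}=\delta$. Equation (\ref{vac}) follows from $t_{eh}^*\Omega_a=\delta_{eh}\delta_{ae_+}\Omega_{e_-}$, and the $\omega_a$ are linearly independent by theorem \ref{tNet}. Covariance under translations and boosts is clear, and (\ref{tc}) gives $J\cn(X)J=\cn(JXJ)$.

By (\ref{tu}), the matrix $(t_{eh})$ is a unitary from $\bigoplus_hQ_{h_-}\ch$ onto $\bigoplus_eP_{e_+}\ch$. Hence
\[
\rho(X)_{ey}=\sum_ht_{eh}Xt_{yh}^*
\]
defines a normal representation of $\cl$. From (\ref{tz}), (\ref{tu}) and the unitarity of $B$, one finds $\rho(z_g)_{ye}=\sum_f\overline{B^{ef}_{gy}}\,z_f$ on $\cd$. Taking the adjoint for the creation part, and using the last equality of (\ref{Bcr}) for the annihilation part, we get
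\[
\rho(\phi_g(u))_{ey}=\sum_fB^{ef}_{gy}\,\phi_f(u),\qquad\rho(P_a)_{ey}=\delta_{ey}\delta_{ae_-}P_{e_+}.
\]
Thus $\rho$ maps left wedge fields to matrices of left wedge fields. By the analytic vector argument of section \ref{sWedge}, $\rho(\cl)$ commutes with the diagonal action of $J\cl J=\cm$. Its entries therefore lie in $\cl$, and $\cn(\cl)\subset\cl$. By covariance, $\cn$ preserves all $\cl(y)$ and $\cm(x)$, and so all $\ca(O)$.

For the fusion rules, let $\mathbf e,\mathbf h$ be paths of length $k$, and put $t_{\mathbf{eh}}=t_{e_kh_k}\cdots t_{e_1h_1}$ and $w_{\mathbf e}=\prod_jw_{e_j}$. For $T$ in the unital algebra generated by the $E_j$ on $K_k$, define
\[
\cn[T](X)=\sum_{\mathbf e,\mathbf e',\mathbf h}w_{\mathbf e}^{-2}\;T_{\mathbf e'\mathbf e}\;t_{\mathbf{eh}}\,X\,t_{\mathbf e'\mathbf h}^* .
\]
This map is completely positive when $T$ is a projection, and $\cn[T\otimes T']=\cn[T']\,\cn[T]$. The matrix $T$ commutes with $(t_{\mathbf{eh}})$ by the first relation in (\ref{Bcr}), and with the weights because they depend only on the ends of the path. So $\cn[TT']=\cn[T'T]$, and equivalent projections give the same map. By (\ref{tc}) and (\ref{tu}),
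\[
\sum_{e:\,e_-=a}w_e\,t_{\bar eh'}\,t_{eh}=w_h\,\delta_{h'\bar h}\,P_aQ_{h_-},
\]
which gives $\cn[E/\delta]=\mathrm{id}$ on observables.

Let $f_j$ be the Jones--Wenzl projection on $K_j$. For $1\le j\le\ell-2$, the projection $f_j\otimes1$ is the sum of $f_{j+1}$ and a projection equivalent to $f_{j-1}\otimes E/\delta$, and $f_{\ell-1}=0$ \cite{GHJ}. Hence the maps $\cn_j=\cn[f_j]$ obey (\ref{fusion}). They are polynomials in $\cn$, so they preserve the local algebras.
\finprf

For $\ell\ge4$, some vertex has at least two neighbours. Then $\cn/\delta$ takes a pure vacuum to a mixed state, so it is not an automorphism. We illustrate this with two examples.

\subsubsection{Example: $\Gamma=A_3$ (tricritical Ising)}

Here $\ell=4$ and $\mu=(1,\sqrt2,1)$. By (\ref{fusion}), $\cn^2=\mathrm{id}+\cn_2$ and $\cn_2^2=\mathrm{id}$. The map $\cn_2$ is the spin reversal, which exchanges $\omega_1$ and $\omega_3$. The map $\cn/\sqrt2$ is the Kramers--Wannier duality:
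\[
\omega_1\mapsto\omega_2,\qquad\omega_3\mapsto\omega_2,\qquad\omega_2\mapsto\tfrac12(\omega_1+\omega_3).
\]
By theorem \ref{tScat}, two kinks with vacuum sequence $2,1,2$ and relative rapidity $\theta$ emerge with the sequence $2,3,2$ with probability $\sinh^2(\theta/4)/\cosh(\theta/2)$.

\subsubsection{Example: $\Gamma=D_4$ (tricritical three-state Potts)}

Here $\ell=6$, with $\mu_0=\sqrt3$ at the centre and $\mu_1=\mu_2=\mu_3=1$. The Hilbert space splits into four vacuum sectors and twelve soliton sectors. The map $\cn/\sqrt3$ sends each of the three ordered vacua to the disordered vacuum $\omega_0$, and sends $\omega_0$ to $\frac13(\omega_1+\omega_2+\omega_3)$.

\end{document}
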